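\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\odd}{odd}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bh}{\boldsymbol{h}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bL}{\boldsymbol{L}}
\newcommand{\bzero}{\boldsymbol{0}}
\newcommand{\p}{\varphi}

\begin{document}

\title[Explicit matrices]{Explicit matrices that are almost strongly badly approximable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{fractional part, Littlewood conjecture, Mahler function, Cauchy determinant, Kronecker sequence}

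\begin{abstract}
We give a closed formula for real matrices of every size that are strongly badly approximable up to a factor $\exp(-c\sqrt{\log H})$, where $H$ is the height and $c$ is effective. The explicit vectors of Baker and Fel'dman lose a factor $H^{-c/\sqrt{\log\log H}}$ or $H^{-c/\log\log H}$. We deduce upper bounds for the sums of L\^e and Vaaler over all boxes, and obtain explicit Kronecker sequences in every dimension whose first $K$ terms have discrepancy at most $\exp(c\sqrt{\log K})$. The matrices are values of power series with small coefficients that violate the analogue of the Littlewood conjecture over $\Q((1/t))$. These series come from a $2$-adic perturbation of the Cauchy determinant.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to write down real matrices for which products of fractional parts can be bounded from below with very little loss. Let $\|x\|$ be the distance from $x$ to $\Z$. Given a real $M\times N$ matrix $A=(\alpha_{mn})$ and a point $\bxi$ in $\Z^N$, put
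\[
P(A\bxi)=\prod_{m=1}^M\Big\|\sum_{n=1}^N\alpha_{mn}\xi_n\Big\|,
\qquad H(\bxi)=\prod_{n=1}^N\bigl(|\xi_n|+1\bigr).
\]
For nonnegative integers $K_1,\dots,K_N$, at least one of them positive, let
\begin{equation}\label{box}
\K=\{\bxi\in\Z^N:|\xi_n|\le K_n\text{ for }1\le n\le N\}.
\end{equation}
L\^e and Vaaler \cite{LV} proved that every matrix $A$ satisfies
\begin{equation}\label{lower}
\sum_{\bxi\in\K\setminus\{\bzero\}}P(A\bxi)^{-1}\gg_{M,N}|\K|(\log|\K|)^M,
\end{equation}
and asked whether a single matrix can attain this order. They showed that it is attained if $A$ is \emph{strongly badly approximable}, which means that $H(\bxi)P(A\bxi)$ is bounded away from zero for $\bxi\ne\bzero$. When $M+N\ge3$ such a matrix would disprove the Littlewood conjecture, and none is expected to exist. Widmer \cite{W} and Fregoli \cite{F} showed how weaker lower bounds for $H(\bxi)P(A\bxi)$ control the sum in \eqref{lower}. So one wants matrices for which this product decays as slowly as possible.

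For almost all $A$ it decays no faster than a power of $\log H(\bxi)$, and Cantor set constructions improve the power \cite{Bad,FK}. These arguments do not produce a formula for any such matrix, and much less is known about numbers that can be written down. Write $H=H(\bxi)$, and suppose that $A$ has a single row or a single column. If its entries are algebraic, and together with $1$ are linearly independent over $\Q$, then Schmidt \cite{S} proved the ineffective bound $HP(A\bxi)\gg_\varepsilon H^{-\varepsilon}$. For distinct nonzero rational powers of $e$, Baker \cite{B65} obtained the lower bound $H^{-c/\sqrt{\log\log H}}$ for large $H$. For linear forms in certain values of confluent hypergeometric functions, Fel'dman \cite{Fe} obtained $H^{-c/\log\log H}$; see also \cite{V}. To our knowledge no better bound has been proved for numbers given by a closed formula when $M+N\ge3$.

We will replace these exponents by $c/\sqrt{\log H}$, for all $M$ and $N$. Fix an odd integer $d\ge\max\{M,N\}$. For an integer $\nu\neq0$ let $\odd(\nu)$ be its largest odd divisor, and define
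\begin{equation}\label{phi}
w=2^{M+N-1},\qquad \p(\nu)=\frac{\odd(\nu)^w}{\nu},\qquad
f_a(z)=\sum_{\substack{\nu\ge1\\ \nu\equiv a\ (\mathrm{mod}\ d)}}\p(\nu)z^\nu .
\end{equation}
For each integer $b\ge2$ our matrix is
\begin{equation}\label{matrix}
A_b=\bigl(f_{m+n}(1/b)\bigr)_{1\le m\le M,\ 1\le n\le N}.
\end{equation}
The bound survives the insertion of a $b$-adic factor, as in the mixed Littlewood problem of de Mathan and Teuli\'e \cite{MT}. If $\xi\ne0$ is an integer, let $|\xi|_b$ be the reciprocal of the largest power of $b$ that divides $\xi$, and set
\[
H_b(\bxi)=H(\bxi)\prod_{n:\ \xi_n\ne0}|\xi_n|_b\le H(\bxi).
\]

\begin{theorem}\label{main}
There is an effectively computable constant $c=c(d,M,N)$ such that
\begin{equation}\label{mainineq}
H_b(\bxi)P(A_b\bxi)\ge b^{-c}\exp\Bigl(-c\sqrt{\log H(\bxi)}\Bigr)
\end{equation}
for all integers $b\ge2$ and all $\bxi\ne\bzero$ in $\Z^N$.
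\end{theorem}

In the two corollaries that follow, $c$ denotes an effectively computable constant that depends only on $b$, $d$, $M$ and $N$.

\begin{corollary}\label{sums}
For every box $\K$ of the form \eqref{box} we have
\[
\sum_{\bxi\in\K\setminus\{\bzero\}}P(A_b\bxi)^{-1}\le|\K|\exp\Bigl(c\sqrt{\log|\K|}\Bigr).
\]
\end{corollary}

The inequality \eqref{lower} comes from a lower bound \cite[Theorem 1.1]{LV} for sums of the truncated function
\[
F_{\bL}(\bx)=\prod_{m=1}^M\min\bigl\{L_m,(2\|x_m\|)^{-1}\bigr\},
\]
in which $L_1,\dots,L_M$ are positive integers. For these sums we get an asymptotic formula.

\begin{corollary}\label{disc}
Let $\cB\subseteq\Z^N$ be a product of finite intervals with $|\cB|\ge2$. If $E\subseteq(\R/\Z)^M$ is a product of arcs, and $|E|$ is its measure, then
\begin{equation}\label{disc1}
\bigl|\#\{\bxi\in\cB:A_b\bxi\in E\}-|\cB||E|\bigr|\le\exp\Bigl(c\sqrt{\log|\cB|}\Bigr).
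\end{equation}
Moreover,
\begin{equation}\label{disc2}
\Big|\sum_{\bxi\in\cB}F_{\bL}(A_b\bxi)-|\cB|\prod_{m=1}^M(1+\log L_m)\Big|
\le L_1\cdots L_M\exp\Bigl(c\sqrt{\log|\cB|}\Bigr).
\end{equation}
\end{corollary}

Thus one explicit matrix attains the order of the lower bound in \cite[Theorem 1.1]{LV}, for all boxes at once, whenever $L_1\cdots L_M\le|\K|\exp(-c\sqrt{\log|\K|})$.

The setting of the Littlewood conjecture is $M=2$ and $N=1$. With $d=3$ and $b=2$ our numbers are
\[
\alpha_1=\sum_{\nu=2,5,8,\dots}\frac{\odd(\nu)^4}{\nu\,2^\nu},\qquad
\alpha_2=\sum_{\nu=3,6,9,\dots}\frac{\odd(\nu)^4}{\nu\,2^\nu}.
\]
For all integers $k\ge2$ they satisfy
\[
k\,\|k\alpha_1\|\,\|k\alpha_2\|\ge k\,|k|_2\,\|k\alpha_1\|\,\|k\alpha_2\|\ge\exp\bigl(-c\sqrt{\log k}\bigr).
\]
By \eqref{disc1}, the first $K$ points $(k\alpha_1,k\alpha_2)$ have unnormalized discrepancy at most $\exp(c\sqrt{\log K})$ modulo one.

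We stress what is not proved here. We do not decide whether strongly badly approximable real matrices exist. Nor do we reach the logarithmic bounds that hold almost everywhere, such as Beck's bound for the discrepancy \cite{Be}. In particular, Corollary \ref{sums} does not give the exact order in \eqref{lower}.

\section{Strongly badly approximable matrices of power series}

Theorem \ref{main} rests on the following statement about the Hankel matrix of $\p$.

\begin{theorem}\label{det}
Let $X$ and $Y$ be finite sets of positive integers with $|X|=|Y|\ge1$. Suppose that $X$ is a disjoint union of at most $M$ arithmetic progressions, that $Y$ is a disjoint union of at most $N$ arithmetic progressions, and that all these progressions have odd common differences. Then
\[
\det\bigl(\p(x+y)\bigr)_{x\in X,\ y\in Y}\ne0 .
\]
\end{theorem}

This has a Diophantine interpretation in $\Q((1/t))$. Give that field the absolute value $|g|=e^{\deg g}$, and let $\|g\|$ be the distance from $g$ to $\Q[t]$.

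\begin{corollary}\label{series}
Let $g_{mn}(t)=\sum_{i\ge0}\p(m+n+di)t^{-i-1}$. Then for all polynomials $\xi_1,\dots,\xi_N$ in $\Q[t]$, not all zero, we have
\begin{equation}\label{series1}
\prod_{m=1}^M\Big\|\sum_{n=1}^Ng_{mn}\xi_n\Big\|\ \prod_{n=1}^N\max\{1,|t\xi_n|\}\ge e^{1-M}.
\end{equation}
\end{corollary}

The existence of such matrices is not new. Davenport and Lewis \cite{DL} disproved the analogue of the Littlewood conjecture over every infinite field of constants, Baker \cite{B64} gave explicit examples in characteristic zero, and L\^e and Vaaler \cite{LV2} treated matrices. Indeed, if $\p(\nu)$ is replaced by $1/\nu$, then Theorem \ref{det} follows from Cauchy's determinant formula. But the least common denominator of $1,1/2,\dots,1/T$ grows exponentially with $T$, and this costs a power of the height when an integer is substituted for $t$.

The function $\p$ keeps the nonvanishing of the Cauchy determinant and avoids this cost. Its first $T$ values have polynomial size and a common denominator at most $T$. They also satisfy $\p(2\nu)=\p(\nu)/2$, which leads to functional equations of Mahler type. The nonvanishing persists because $\odd(\nu)^w$ is $2$-adically close to $1$. We use this closeness in an analytic form, on whole residue classes, so that the required precision does not depend on the size of the determinant.

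Series with a similar self-similarity disprove the $t$-adic Littlewood conjecture in odd characteristic, by work of Adiceam, Nesharim and Lunnon \cite{ANL} and of Lai and Sprang \cite{LS}. That problem concerns a single progression of rows and a single progression of columns; see also \cite{eight}.

The passage from Hankel determinants to rational approximations of one Mahler number was used by Bugeaud \cite{Bu}. Badziahin and Zorin \cite{BZ} made it quantitative for the Thue--Morse constant, with a loss of the form $\exp(-c\sqrt{\log H\log\log H})$, by balancing the order of a Pad\'e approximant against the number of iterations of the functional equation. We use the same balancing in Section \ref{secmain}.

\section{Two-adic estimates for rational functions}

Let $|\ |_2$ be the $2$-adic absolute value. By a \emph{class} we mean a set $C=a+2^j\Z$, where $a$ and $j\ge0$ are integers. Any two classes are disjoint or nested. We call $u=2^{-j}(z-a)$ a local variable for $C$.

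For a polynomial $R$ in $\Q[z]$, let $|R|_C$ be the largest $2$-adic absolute value of its coefficients as a polynomial in $u$. This does not depend on the choice of $a$ in $C$. By Gauss's lemma it extends to a non-archimedean absolute value on $\Q(z)$. For an integer $n$ we have
\begin{equation}\label{linear}
|z-n|_C=\max\{2^{-j},|a-n|_2\}.
\end{equation}

Suppose that all finite poles of $R\in\Q(z)$ are integers. We write $R_C^-$ for the sum of the principal parts of $R$ at its poles in $C$, and we put $R_C^+=R-R_C^-$. The next lemma is a simple case of the non-archimedean Mittag-Leffler decomposition.

\begin{lemma}\label{ML}
Let $R$ be as above, and let $C$ and $C_0$ be classes.
\begin{itemize}
\item[(i)] The number $|R_C^+|_C$ is the supremum of the $2$-adic absolute values of the coefficients in the expansion of $R_C^+$ in powers of $u$. The same holds for $R_C^-$ and its expansion in powers of $u^{-1}$.
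\item[(ii)] We have $|R|_C=\max\{|R_C^+|_C,|R_C^-|_C\}$.
\item[(iii)] If $C_0\subseteq C$, then $|R_C^+|_{C_0}\le|R|_C$.
\item[(iv)] If $C_0\not\subseteq C$, then $|R_C^-|_{C_0}\le|R|_C$.
\end{itemize}
\end{lemma}

\begin{proof}
In terms of $u$ we can write
\[
R_C^+=\frac{p_+(u)}{\prod_i(1-\theta_iu)},\qquad
R_C^-=\frac{p_-(u)}{\prod_{i=1}^r(u-n_i)},
\]
where $p_\pm$ are in $\Q[u]$, $\deg p_-<r$, $|\theta_i|_2<1$, and the $n_i$ are integers. Both denominators have absolute value $1$ at $C$, so $|R_C^\pm|_C=|p_\pm|_C$. Part (i) follows because $1-\theta_iu$ is a unit in $\Z_2[[u]]$ and $1-n_iu^{-1}$ is a unit in $\Z_2[[u^{-1}]]$.

For (ii) we may assume that $R\ne0$, and multiply $R$ by a power of $2$ so that the maximum is $1$. Modulo $2$, the function $R_C^+$ becomes a polynomial in $u$, and $R_C^-$ becomes a rational function that vanishes at infinity. They are not both zero, so their sum is not zero. Hence $|R|_C=1$.

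If $C_0\subseteq C$, then $|u|_{C_0}\le1$. Therefore $|p_+|_{C_0}\le|p_+|_C$ and $|1-\theta_iu|_{C_0}=1$, and (iii) follows from (ii).

If $C_0\not\subseteq C$, then $C_0$ contains $C$ or is disjoint from it. In both cases \eqref{linear} shows that $|u-n|_{C_0}$ has the same value $\rho\ge1$ for all integers $n$. Thus
\[
|R_C^-|_{C_0}\le|p_-|_C\,\rho^{r-1}\rho^{-r}\le|R_C^-|_C,
\]
and (iv) follows from (ii).
\end{proof}

If $C$ is a class modulo $2^{j+1}$, we write $C'=C+2^j$. Thus $x-y$ is exactly divisible by $2^j$ whenever $x\in C$ and $y\in C'$.

\begin{lemma}\label{error}
Let $C$ be a class modulo $2^{j+1}$, and let $c_y$ be rational numbers indexed by finitely many points $y$ of $C'$. Put
\[
R(z)=\sum_y\frac{c_y}{z-y},\qquad
E(z)=\sum_yc_y\,\frac{\bigl(2^{-j}(z-y)\bigr)^w-1}{z-y}.
\]
Then $|E|_C\le(4w)^{-1}|R|_{C'}$.
\end{lemma}

\begin{proof}
Fix $a$ in $C'$, write $y=a+2^{j+1}n_y$, and let $\mu_i=\sum_yc_yn_y^i$ for $i\ge0$. Then
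\[
R(a+2^{j+1}u)=2^{-j-1}\sum_{i\ge0}\mu_iu^{-i-1},
\]
so Lemma \ref{ML}(i) gives
\begin{equation}\label{moments}
|\mu_i|_2\le2^{-j-1}|R|_{C'}.
\end{equation}
On the other hand,
\[
E(a+2^j+2^{j+1}u)=2^{-j}\sum_yc_y\,h(u-n_y),\qquad h(u)=\frac{(1+2u)^w-1}{1+2u}.
\]
Because $w$ is a power of $2$, repeated squaring shows that $(1+2u)^w\equiv1$ modulo $2w\Z[u]$. Hence $h(u)=\sum_lh_lu^l$ with $|h_l|_2\le(2w)^{-1}$ and $|h_l|_2\to0$. The coefficient of $u^i$ in $\sum_yc_yh(u-n_y)$ is therefore the $2$-adically convergent sum
\[
\sum_{l\ge i}(-1)^{l-i}\binom{l}{i}h_l\,\mu_{l-i}.
\]
The function $E$ has no pole in $C$. By Lemma \ref{ML}(i) and \eqref{moments},
\[
|E|_C\le2^j(2w)^{-1}2^{-j-1}|R|_{C'}=(4w)^{-1}|R|_{C'}.\qedhere
\]
\end{proof}

\section{Minors and functional equations}

Hadamard's inequality would bound the minors in the next lemma by $T^{O(T)}$. The sharper estimate keeps a factor $\log\log H$ out of Theorem \ref{main}.

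\begin{lemma}\label{minors}
Let $T$ be a positive integer, and let $2^J\le2T<2^{J+1}$. Then $2^J\p(\nu)$ is an integer for $1\le\nu\le2T$, and every minor of the matrix
\[
\Phi=\bigl(2^J\p(x+y)\bigr)_{1\le x,y\le T}
\]
has absolute value at most $\exp(4w(w+1)T)$.
\end{lemma}

\begin{proof}
If $2^v$ exactly divides the positive integer $\nu$, then
\begin{equation}\label{local}
\p(\nu)=2^{-v}(2^{-v}\nu)^{w-1},
\end{equation}
and the first assertion follows.

For $j\ge0$ write $\Phi=\Phi_j'+\Phi_j''$, where $\Phi_j''$ retains the entries with $2^j\mid x+y$ and is zero elsewhere. By \eqref{local}, each row of $\Phi'_j$ is given on each class modulo $2^j$ by a polynomial in $y$ of degree less than $w$. So $\Phi_j'$ has rank at most $w2^j$, and $\Phi_0'=0$. Each row and each column of $\Phi_j''$ has at most $2T/2^j$ nonzero entries, and these lie between $0$ and $(2T/2^j)^w$. So the Euclidean operator norm of $\Phi_j''$ is at most $(2T/2^j)^{w+1}$.

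Let $\sigma_1\ge\dots\ge\sigma_T$ be the singular values of $\Phi$. Given $i$, take $j=0$ if $i\le2w$, and otherwise choose $j$ with $w2^j<i\le w2^{j+1}$. In both cases $\Phi_j'$ has rank less than $i$, and $2^j\ge i/(2w)$. Hence $\sigma_i\le(4wT/i)^{w+1}$. A minor of order $D$ has absolute value at most
\[
\sigma_1\cdots\sigma_D\le\biggl(\frac{(4wT)^D}{D!}\biggr)^{w+1}\le\exp\bigl(4w(w+1)T\bigr).\qedhere
\]
\end{proof}

\begin{lemma}\label{mahler}
Let $b\ge2$ and $k\ge0$ be integers with $2^k\equiv1\pmod d$. Put $B=b^{2^k}$ and $Q=(B^d-1)^w$. Then the matrix $2^kQA_b-QA_B$ has integer entries.
\end{lemma}

\begin{proof}
The terms of $2^kf_a(z)$ with $2^k\mid\nu$ sum to $f_a(z^{2^k})$. Let $q=2^kd$. The remaining indices form finitely many progressions $\nu_0+qi$, where $i\ge0$, $1\le\nu_0\le q$ and $2^k\nmid\nu_0$. By \eqref{local}, the number $2^k\p(\nu_0+qi)$ is a polynomial in $i$ of degree $w-1$ with integer coefficients. Its $w$-th difference vanishes. It follows that
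\[
(1-z^q)^w\bigl(2^kf_a(z)-f_a(z^{2^k})\bigr)
\]
is a polynomial of degree at most $qw$ with integer coefficients. Now put $z=1/b$ and multiply by $b^{qw}$.
\end{proof}

\section{Proof of Theorem \ref{det} and Corollary \ref{series}}

Let $Y^*=\{-y:y\in Y\}$, a set disjoint from $X$. Suppose that rational numbers $c_y$ satisfy
\begin{equation}\label{kernel}
\sum_{y\in Y^*}c_y\,\p(x-y)=0\quad\text{for all $x$ in $X$}.
\end{equation}
We must show that they all vanish. Choose $J$ with $2^J>\max X+\max Y$, and let $\cC$ be the finite set of all classes with modulus $2,4,\dots,2^J$. Define
\[
G(z)=\sum_{y\in Y^*}\frac{c_y}{z-y},\qquad
W(z)=\frac{\prod_{x\in X}(z-x)}{\prod_{y\in Y^*}(z-y)}.
\]
For a class $C\in\cC$ with modulus $2^{j+1}$, define
\[
E_C(z)=\sum_{y\in Y^*\cap C'}c_y\,\frac{\bigl(2^{-j}(z-y)\bigr)^w-1}{z-y}.
\]
This function has no pole in $C$. Finally, let
\[
\eta=\max_{C\in\cC}|E_C/W|_C.
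\]
We will prove that $\eta\le\eta/2$.

For $x\in X$ and $y\in Y^*$ there is exactly one class $C\in\cC$ with $x\in C$ and $y\in C'$. For this class, $2^{-j}(x-y)=\odd(x-y)$. Hence \eqref{kernel} says that
\begin{equation}\label{kernel2}
G(x)+\sum_{C\ni x}E_C(x)=0\quad\text{for all $x$ in $X$},
\end{equation}
where here and below $C$ runs over $\cC$. Because $|X|=|Y^*|$, the function $G/W$ vanishes at infinity. Its poles are simple and lie in $X$. The poles of $E_C/W$ in $C$ are also simple and lie in $X$. Therefore
\[
\frac GW=\sum_{x\in X}\frac{G(x)}{W'(x)(z-x)},\qquad
\Bigl(\frac{E_C}{W}\Bigr)_C^-=\sum_{x\in X\cap C}\frac{E_C(x)}{W'(x)(z-x)},
\]
where $W'$ is the derivative of $W$. Then \eqref{kernel2} gives
\begin{equation}\label{global}
\frac GW=-\sum_{C}\Bigl(\frac{E_C}{W}\Bigr)_C^-.
\end{equation}

Fix $C_0$ in $\cC$, and put $G_0=G+\sum_{C\supseteq C_0}E_C$. From \eqref{global} we obtain
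\[
\frac{G_0}{W}=\sum_{C\supseteq C_0}\Bigl(\frac{E_C}{W}\Bigr)_C^+
-\sum_{C\not\supseteq C_0}\Bigl(\frac{E_C}{W}\Bigr)_C^- .
\]
Parts (iii) and (iv) of Lemma \ref{ML} bound every term on the right by $\eta$ at $C_0$. The ultrametric inequality yields $|G_0/W|_{C_0}\le\eta$. The difference $G_0-G$ has no pole in $C_0$, so $G_0$ and $G$ have the same principal parts there. By Lemma \ref{ML}(ii),
\begin{equation}\label{principal}
|G^-_{C_0}|_{C_0}\le|G_0|_{C_0}\le\eta\,|W|_{C_0}.
\end{equation}
We take $C_0=C'$ in \eqref{principal}, and apply Lemma \ref{error} with $R=G_{C'}^-$. This gives
\begin{equation}\label{contract}
|E_C/W|_C\le\frac{\eta}{4w}\,\frac{|W|_{C'}}{|W|_C}\quad\text{for every $C$ in $\cC$}.
\end{equation}

It remains to compare the two absolute values of $W$. By \eqref{linear}, the ratio $|z-n|_{C'}/|z-n|_C$ equals $2$ if $n\in C$, equals $1/2$ if $n\in C'$, and equals $1$ for all other integers $n$. So $|W|_{C'}/|W|_C=2^s$, where
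\[
s=\bigl(|X\cap C|-|X\cap C'|\bigr)-\bigl(|Y^*\cap C|-|Y^*\cap C'|\bigr).
\]
A progression with odd common difference runs cyclically through all residues modulo any power of $2$. The numbers of its terms in $C$ and in $C'$ therefore differ by at most $1$, and so $s\le M+N$. Since $4w=2^{M+N+1}$, the inequality \eqref{contract} shows that $\eta\le\eta/2$.

Thus $\eta=0$, and every $E_C$ is zero. By \eqref{global} we have $G=0$, so that all the $c_y$ vanish. This proves Theorem \ref{det}.

To prove Corollary \ref{series}, write $\xi_n=\sum_{0\le j<s_n}\xi_{nj}t^j$, where $s_n=1+\deg\xi_n$ if $\xi_n\neq0$, and $s_n=0$ otherwise. Let $D=\sum_ns_n$, so that the second product in \eqref{series1} is $e^D$. For $i\ge0$ the coefficient of $t^{-i-1}$ in $\sum_ng_{mn}\xi_n$ is
\begin{equation}\label{coeff}
\sum_{n=1}^N\sum_{0\le j<s_n}\p\bigl((m+di)+(n+dj)\bigr)\xi_{nj}.
\end{equation}
If \eqref{series1} fails, then the first product is at most $e^{-D-M}$. So there are integers $r_m\ge0$ with sum $D$ such that \eqref{coeff} vanishes whenever $0\le i<r_m$. This contradicts Theorem \ref{det} for the sets
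\[
X=\{m+di:1\le m\le M,\ 0\le i<r_m\},\qquad Y=\{n+dj:1\le n\le N,\ 0\le j<s_n\}.
\]
The progressions within each set are disjoint because $d\ge\max\{M,N\}$.

\section{Proof of Theorem \ref{main}}\label{secmain}

All constants in this section are effectively computable and depend only on $d$, $M$ and $N$. We first treat points whose height is not too large in terms of the base.

\begin{proposition}\label{range}
There is a constant $c_1$ with the following property. If $B\ge2$ is an integer, $\bxi\ne\bzero$ is in $\Z^N$, and
\begin{equation}\label{hyp}
(\log B)^2\ge c_1\log\bigl(BH(\bxi)\bigr),
\end{equation}
then $H_B(\bxi)P(A_B\bxi)>B^{-d(3M+4N)}$.
\end{proposition}

\begin{proof}
Put $\lambda=B^d$, and assume that the conclusion is false. We will construct a nonzero integer of absolute value less than $1$. Choose real numbers $\delta_m$ with
\[
\delta_m\equiv\sum_{n=1}^Nf_{m+n}(1/B)\,\xi_n\pmod 1,\qquad|\delta_m|\le\tfrac12 .
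\]

We begin by selecting a minor. Let $s_n$ be the least integer with $|\xi_n|+1\le\lambda^{s_n-2}$. Let $\lambda^{e_n}$ be the largest power of $\lambda$ that divides $\xi_n$, with $e_n=0$ if $\xi_n=0$. Then $0\le e_n\le s_n-2$. The positive integer $D=\sum_n(s_n-e_n)$ satisfies $\lambda^D\le\lambda^{4N}H_B(\bxi)$. By our assumption,
\begin{equation}\label{small}
\prod_{m=1}^M|\delta_m|\le\lambda^{-D-3M}.
\end{equation}
Let $\rho_m$ be the largest integer with $|\delta_m|\le\lambda^{-\rho_m-2}$, where $\rho_m=\infty$ if $\delta_m=0$. From \eqref{small} we get $\sum_m\rho_m>D$. Hence there are a nonempty set $I\subseteq\{1,\dots,M\}$ and positive integers $r_m$, for $m\in I$, such that
\[
\sum_{m\in I}r_m=D,\qquad|\delta_m|\le\lambda^{-r_m-2}.
\]
Define
\[
X=\{m+di:m\in I,\ 0\le i<r_m\},\qquad
Y=\{n+dj:1\le n\le N,\ e_n\le j<s_n\}.
\]
Let $x_m=m+dr_m$ be the first term beyond the $m$-th progression of $X$, and let $y_n=n+d(s_n-1)$ be the last term of the $n$-th progression of $Y$. All these integers are at most
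\begin{equation}\label{T}
T=d\Bigl(1+\sum_{n=1}^Ns_n\Bigr)\ll\frac{\log(BH(\bxi))}{\log B}.
\end{equation}
Let $J$ be as in Lemma \ref{minors}, and write $\psi(\nu)=2^J\p(\nu)$. By Theorem \ref{det},
\[
\tau=\det\bigl(\psi(x+y)\bigr)_{x\in X,\ y\in Y}
\]
is a nonzero integer.

Next we produce a supply of integers. Let
\[
Y_\infty=\{n+dj:1\le n\le N,\ j\ge e_n\},
\]
and put $v_y=\xi_nB^{-y}$ for $y=n+dj$ in $Y_\infty$. If $1\le x\le T$ and $x\equiv m\pmod d$ with $m\in I$, put $u_x=B^x\delta_m$. For each such $x$ we claim that
\begin{equation}\label{integer}
Z_x=\sum_{y\in Y_\infty}\psi(x+y)v_y-2^Ju_x
\end{equation}
is an integer. Indeed,
\[
2^Ju_x\equiv\sum_{n=1}^N\ \sum_{\substack{\nu\ge1\\ \nu\equiv m+n\ (\mathrm{mod}\ d)}}\psi(\nu)\,\xi_nB^{x-\nu}\pmod 1 .
\]
The terms with $\nu\le x$ are integers. The other terms have $\nu=x+n+dj$ with $j\ge0$. Those with $j<e_n$ are also integers, because $\nu\le2T$ and $B^{n+dj}$ divides $\xi_n$. What remains is the sum in \eqref{integer}, which proves the claim.

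Let $\mu$ be the largest of the numbers $|u_{x_m}|$, for $m\in I$, and $|v_{y_n}|$, for $1\le n\le N$. Since $\bxi\ne\bzero$, our choices of $r_m$ and $s_n$ give
\begin{equation}\label{mu}
0<\mu\le\lambda^{-1}.
\end{equation}
We also have
\begin{equation}\label{decay}
|u_x|\le\mu\lambda^{-1}\quad(x\in X),\qquad
|v_{y_n+di}|\le\mu\lambda^{-i}\quad(i\ge1).
\end{equation}
We now form an integer combination $Z=\sum_xa_xZ_x$ that isolates a term of size $\mu$.

If $\mu=|v_{y_n}|$ for some $n$, let the $a_x$, for $x\in X$, be the cofactors of the column $y_n$ in $\tau$. Then $\sum_xa_x\psi(x+y)$ equals $\tau$ for $y=y_n$, and vanishes for all other $y$ in $Y$. In this case set $\Theta=\tau v_{y_n}$.

Otherwise $\mu=|u_{x_m}|$ for some $m\in I$. By Cramer's rule there are integers $a_x$, for $x\in X\cup\{x_m\}$, such that $a_{x_m}=\tau$ and $\sum_xa_x\psi(x+y)=0$ for all $y$ in $Y$. In this case set $\Theta=-2^J\tau u_{x_m}$.

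In both cases there are at most $T$ coefficients $a_x$, each of which is, up to sign, a minor of the matrix in Lemma \ref{minors}. Moreover,
\[
Z-\Theta=\sum_xa_x\sum_{n=1}^N\sum_{i\ge1}\psi(x+y_n+di)\,v_{y_n+di}-2^J\sum_{x\in X}a_xu_x .
\]
We have $0<\psi(x+y_n+di)\le2T(2T+di)^w$ and $\lambda\ge2$. By \eqref{decay}, the sum over $n$ and $i$ is $O(T^{w+1}\mu\lambda^{-1})$. Lemma \ref{minors} and \eqref{decay} now give a constant $c_2$ such that
\[
|Z-\Theta|\le e^{c_2T}\mu\lambda^{-1},\qquad\mu\le|\Theta|\le e^{c_2T}\mu .
\]
If $c_1$ is large enough, then \eqref{hyp} and \eqref{T} imply that $\lambda>2e^{c_2T}$. Using \eqref{mu} we find that
\[
0<\mu/2\le|Z|\le2e^{c_2T}\lambda^{-1}<1 .
\]
This is impossible, since $Z$ is an integer.
\end{proof}

We now prove Theorem \ref{main}. Let $\bxi\neq\bzero$, so that $H=H(\bxi)\ge2$. Let $\ell$ be the least positive integer with $2^\ell\equiv1\pmod d$, and let $c_3$ be a large constant. Choose the least nonnegative multiple $k$ of $\ell$ for which $B=b^{2^k}$ satisfies $\log B\ge c_3\sqrt{\log H}$. Then
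\begin{equation}\label{B}
\log B\le\max\bigl\{\log b,\ 2^\ell c_3\sqrt{\log H}\bigr\}.
\end{equation}
Let $Q=(B^d-1)^w$. Since
\[
\log\bigl(BH(Q\bxi)\bigr)\le(1+dwN)\log B+\log H,
\]
the point $Q\bxi$ satisfies \eqref{hyp} once $c_3$ is large enough.

By Lemma \ref{mahler} we have $P(A_BQ\bxi)\le(2^kQ)^MP(A_b\bxi)$. If $\xi_n\ne0$ then $|Q\xi_n|_B\le B|\xi_n|_b$, and so $H_B(Q\bxi)\le(BQ)^NH_b(\bxi)$. As $2^k\le B$ and $Q\le B^{dw}$, Proposition \ref{range} gives
\[
B^{-d(3M+4N)}<H_B(Q\bxi)P(A_BQ\bxi)\le B^{(dw+1)(M+N)}H_b(\bxi)P(A_b\bxi).
\]
Together with \eqref{B}, this proves \eqref{mainineq}.

\section{Proof of Corollary \ref{sums} and Corollary \ref{disc}}

In this section the constants may also depend on $b$. If $\bxi\ne\bzero$ is a difference of two points of $\K$, then $H(\bxi)\le|\K|$. By Theorem \ref{main} every such point, and in particular every nonzero point of $\K$, satisfies
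\begin{equation}\label{U}
P(A_b\bxi)\ge U^{-1},\qquad U=|\K|\exp\Bigl(c_4\sqrt{\log|\K|}\Bigr).
\end{equation}
Sort the nonzero points of $\K$ according to the positive integers $j_1,\dots,j_M$ for which
\[
2^{-j_m-1}<\|(A_b\bxi)_m\|\le2^{-j_m},
\]
and write $j=j_1+\dots+j_M$. A nonempty group has $2^j\le U$, so there are at most $(\log_2U)^M$ nonempty groups.

Modulo $\Z^M$, the points $A_b\bxi$ from one group lie in a box of volume $2^{M-j}$. Cut this box along its first coordinate into $\lfloor2^{M-j}U\rfloor+1$ equal boxes. Each has volume less than $U^{-1}$, so by \eqref{U} it contains $A_b\bxi$ for at most one $\bxi$ in $\K$. Thus the group has at most $2^{M+1-j}U$ members, and each contributes at most $2^{M+j}$ to the sum. We conclude that
\[
\sum_{\bxi\in\K\setminus\{\bzero\}}P(A_b\bxi)^{-1}\le2^{2M+1}U(\log_2U)^M,
\]
which proves Corollary \ref{sums}.

For Corollary \ref{disc} we use the Erd\H{o}s--Tur\'an--Koksma inequality \cite[Theorem 1.21]{DT}. For $\bh$ in $\Z^M$ let $r(\bh)=\prod_m\max\{1,|h_m|\}$. The inequality implies that for any points $\bx_1,\dots,\bx_V$ in $(\R/\Z)^M$ and any product of arcs $E$,
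\[
\bigl|\#\{i:\bx_i\in E\}-V|E|\bigr|\ll_M
1+\sum_{0<|\bh|_\infty\le V}\frac1{r(\bh)}\Big|\sum_{i=1}^Ve^{2\pi\sqrt{-1}\,\bh\cdot\bx_i}\Big| .
\]
We apply it to the $V=|\cB|$ points $A_b\bxi$ with $\bxi\in\cB$. The exponential sum is a product of $N$ geometric sums, so its absolute value is at most $P(A_b^T\bh)^{-1}$. The transpose $A_b^T$ is the matrix \eqref{matrix} with $M$ and $N$ interchanged, and therefore Corollary \ref{sums} applies to it.

Sort the points $\bh$ according to the integers $j_m\ge0$ with $2^{j_m}\le\max\{1,|h_m|\}<2^{j_m+1}$. The group that contains $\bh$ lies in a box of the form \eqref{box} with at most $4^Mr(\bh)\le(4V)^M$ points. So it contributes at most $4^M\exp(c\sqrt{M\log4V})$. There are at most $(1+\log_2V)^M$ groups, and \eqref{disc1} follows.

Finally, for positive numbers $t_1,\dots,t_M$ let $\chi_{t_1,\dots,t_M}$ be the indicator function of the product of arcs defined by $\|x_m\|\le(2t_m)^{-1}$. This set has measure $\prod_m\min\{1,t_m^{-1}\}$, and
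\[
F_{\bL}(\bx)=\int_0^{L_1}\!\!\cdots\int_0^{L_M}\chi_{t_1,\dots,t_M}(\bx)\,dt_M\cdots dt_1 .
\]
Integrating \eqref{disc1} over these sets gives \eqref{disc2}.

\end{document}
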